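\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Qu}[Th]{Question}
\newtheorem{Rk}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\begin{document}

\title[Cancellation for rational surfaces]{Cancellation for rational surfaces\\ over non-closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Zariski's cancellation problem for geometrically rational surfaces over a field of characteristic zero. For every $m$ we prove that a factor $\PP^m$ can be cancelled from each minimal surface whose $K^2$ is sufficiently negative. It follows that no fixed number of additional variables makes all surfaces with a rational point and a stably permutation Picard module rational. We also construct surfaces that become birational to Fano varieties with canonical singularities after adding variables, the number of variables needed being arbitrarily large. The main tool is a bound on the number of non-split fibres in a pencil of rationally connected varieties. We apply it to finite subgroups of the plane Cremona group as well.
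\end{abstract}

\maketitle

\section{Introduction}

This paper is about the birational type of $X\times\PP^m$, where $X$ is a smooth, projective, geometrically rational surface over a field $k$. Throughout, $k$ has characteristic zero, varieties are geometrically integral, and $\overline X=X\times_k\bar k$.

\begin{Def}
We say that $X$ \emph{cancels} $\PP^m$ if every $k$-surface $X'$ such that $X'\times\PP^m$ is birational to $X\times\PP^m$ is itself birational to $X$. The \emph{level} of $X$ is the least $m$ for which $X\times\PP^m$ is $k$-rational. Thus $X$ is stably rational if and only if its level is finite.
\end{Def}

If $X$ is stably rational, then $X(k)\neq\emptyset$ and the Galois module $\Pic(\overline X)$ is stably permutation \cite{Ma}, \cite{CTS}. Whether the converse holds is an old problem, see \cite{CTS}, \cite{TY}. The first non-rational surfaces for which it was established are those of Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS}. They have level at most $3$, and in fact at most $2$ \cite{SB}. Recently Tschinkel and Zhang \cite{TZ} proved the converse for all quartic del Pezzo surfaces, by showing that their universal torsors are rational as soon as they have a point. Only finitely many modules occur there, so the level is again bounded by an absolute constant. For conic bundles with six or more degenerate fibres, universal torsors with a point need not be stably rational \cite{UT}.

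Minimal surfaces with a stably permutation Picard module exist with arbitrarily negative $K^2$. So there is a uniform version of the problem.

\begin{Qu}\label{q:main}
Is there an integer $m$ such that $X\times\PP^m$ is $k$-rational whenever $X(k)\ne\emptyset$ and $\Pic(\overline X)$ is stably permutation?
\end{Qu}

We show that the answer is no. The reason is that, for each $m$, the failure of cancellation is confined to surfaces of bounded $K^2$.

\begin{ThA} (cf. Theorem \ref{th:cancel})
For every $m$ there is an integer $c(m)$, independent of $k$, such that every $k$-minimal geometrically rational surface $X$ with $K_X^2<-c(m)$ cancels $\PP^m$ and has level greater than $m$.
\end{ThA}

The proof gives more: $X\times\PP^m$ is not birational to any Fano variety with canonical singularities (for short, a \emph{canonical Fano variety}). This stronger property can be lost when $m$ grows, so that even for surfaces it has no stable range.

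\begin{ThB} (cf. Theorem \ref{th:ex})
For every $m$ there is a smooth projective surface $X$ over $\QQ$ such that

$\bullet$ $X(\QQ)\neq\emptyset$ and $\Pic(\overline X)$ is stably permutation;

$\bullet$ $X$ is rational over every completion of $\QQ$;

$\bullet$ $X\times\PP^m$ is not birational to a canonical Fano variety, and in particular it is not $\QQ$-rational;

$\bullet$ for some $n>m$, the variety $X\times\PP^n$ is birational to a canonical Fano variety.
\end{ThB}

Both theorems come from a statement valid in any dimension. By a \emph{pencil} we mean a morphism $f\colon Y\to B$ of smooth projective $k$-varieties, where $B$ is a curve of genus zero and the geometric generic fibre is integral and rationally connected. Let $b\in B(\bar k)$. A component of the fibre $\overline Y_b$ is \emph{split} if it has multiplicity one and is stable under $\Gal(\bar k/k(b))$. Following Skorobogatov \cite{Sk}, we call the fibre \emph{non-split} if it has no such component. Fibres are always counted over $\bar k$.

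\begin{ThC} (cf. Theorem \ref{th:pencil})
For every $N$ there is an integer $r(N)$ such that a pencil on a $k$-rational variety of dimension $N$ has at most $r(N)$ non-split fibres.
\end{ThC}

For $N=2$ this is due to Iskovskikh \cite{Is1}. Sarkisov \cite{Sa} and Koll\'ar \cite{Ko} obtained results of the same kind for conic bundles of higher dimension. In our situation the fibres are arbitrary rationally connected varieties, and they have too many birational models to be examined one by one.

The proof has two ingredients. The first is the termination of adjunction along the fibres, as in the method of Noether and Fano. We use it to factor the pencil through a variety of smaller dimension. The second consists of two theorems of Birkar: the boundedness of Fano varieties \cite{Bi1}, and the bound on the singularities of the base of a Fano fibration \cite{Bi2}. They show that only a bounded number of non-split fibres is lost at each step, provided that a component lying in the boundary of a pair is allowed to count as non-split. The idea of controlling birational maps in arbitrary dimension through the boundedness of Fano varieties is taken from \cite{BLZ}.

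\begin{Rk}\label{rem:open}
We do not decide whether the surfaces of Theorem B are stably rational. What follows from the theorem is an alternative: either the converse to the necessary condition above is false, or stably rational surfaces over $\QQ$ have unbounded level. Section \ref{sec:concl} explains why our method stops here.
\end{Rk}

\section{Preliminaries on pairs}\label{sec:prelim}

Here we collect the results of the minimal model program that are needed for Theorem C. Divisors have rational coefficients, and $\sim$ denotes $\QQ$-linear equivalence.

$\bullet$ A \emph{pair} $(W,\Theta)$ consists of a normal projective variety and an effective divisor such that $K_W+\Theta$ is $\QQ$-Cartier. It is \emph{$\eps$-lc} if all its log discrepancies are at least $\eps$. This holds if $W$ is smooth and $\Theta$ has simple normal crossings (snc) over $\bar k$ and coefficients at most $1-\eps$. A \emph{contraction} is a surjective morphism of normal projective varieties with geometrically connected fibres.

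$\bullet$ Let $Y$ be smooth and projective. Let $\Theta_t$, $0\le t\le1$, be a segment, with rational ends, of big effective divisors supported on an snc divisor and having coefficients less than $1$. Put $D_t=K_Y+\Theta_t$. By \cite[Theorems C, D, E, Corollaries 1.1.5 and 3.9.2]{BCHM} we have the following.
\begin{enumerate}
\item[(M1)] The set of $t$ for which $D_t$ is pseudo-effective is empty or a closed interval with rational ends. For rational $t$ in it, $D_t$ is $\QQ$-linearly equivalent to an effective divisor.
\item[(M2)] Suppose that all the $D_t$ are pseudo-effective. Then there are a rational $t_1>0$ and a birational map $Y\dashrightarrow W$ to a $\QQ$-factorial projective variety, extracting no divisors, with the following properties for all rational $t\in[0,t_1]$. The image $D_{t,W}$ of $D_t$ is semiample. On a common resolution, the pull-back of $D_t$ minus that of $D_{t,W}$ is effective and exceptional over $W$.
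\end{enumerate}
These statements hold over any field of characteristic zero, see \cite{LM}.

$\bullet$ By \cite[Corollary 1.2]{Bi1}, the varieties $W$ of dimension at most $N$ over an algebraically closed field that carry an $\eps$-lc pair $(W,\Theta)$, with $\Theta$ big and $K_W+\Theta\sim0$, form a bounded family. They are rationally connected, so the rank of the class group $\Cl(W)$ is at most the second Betti number of a resolution. Hence
\begin{equation}\label{eq:rank}
\operatorname{rank}\Cl(W)\le\rho(N,\eps)
\end{equation}
for some constant $\rho(N,\eps)$.

$\bullet$ Let $(W,\Theta)$ be an $\eps$-lc pair of dimension at most $N$, and let $\pi\colon W\to V$ be a contraction with $K_W+\Theta\sim\pi^*D$. The canonical bundle formula \cite{Am} provides, on a sufficiently high resolution $\nu\colon Z\to V$, a decomposition
$$\nu^*D\sim K_Z+\Delta_Z+M_Z$$
with $M_Z$ nef. The divisor $\Delta=\nu_*\Delta_Z$ is effective. Its coefficient at a prime divisor $C$ is one minus the log canonical threshold of $\pi^*C$ over the generic point of $C$. If $-K_W$ is big over $V$, then by \cite[Theorem 1.1]{Bi2} all log discrepancies of $(Z,\Delta_Z)$ are at least a constant $\delta(N,\eps)>0$.

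We shall use the last result in the following form.

\begin{Lm}\label{lem:base}
Given $N$ and $\eps$, there is a rational $\eps'\in(0,1/2]$ with the following property. Let $(W,\Theta)$ be a $\QQ$-factorial $\eps$-lc pair of dimension at most $N$ with $\Theta$ big. Let $\pi\colon W\to V$ be a contraction with $\dim V>0$ and $K_W+\Theta\sim\pi^*D$. Then there is an $\eps'$-lc pair $(V,\Theta_V)$ such that
\begin{enumerate}
\item[(i)] $K_V+\Theta_V\sim D$, and the support of $\Theta_V$ contains an ample divisor;
\item[(ii)] if a prime divisor $E\subset\overline W$ dominates a prime divisor $C\subset\overline V$ whose coefficient in $\Theta_V$ is at most $1/3$, then $E$ has multiplicity one in $\pi^*C$ and coefficient at most $1/3$ in $\Theta$.
\end{enumerate}
\end{Lm}

\begin{proof}
Write $\Theta\sim A+G+\pi^*H$, where $A$ is a general ample divisor with small coefficients, $G$ is effective, and $H$ is ample on $V$. Put $\Theta'=(1-s)\Theta+s(A+G)$. For small $s>0$ the pair $(W,\Theta')$ is $\eps/2$-lc, and every coefficient of $\Theta$ that exceeds $1/3$ still exceeds $1/3$ in $\Theta'$. We have $K_W+\Theta'\sim\pi^*(D-sH)$, and $-K_W$ is big over $V$. The canonical bundle formula gives
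$$\nu^*D\sim K_Z+\Delta_Z+M_Z+s\nu^*H,$$
where the log discrepancies of $(Z,\Delta_Z)$ are at least $\delta=\delta(N,\eps/2)$. We may assume that $\delta$ is rational and at most $1$.

The divisor $M_Z+\frac s2\nu^*H$ is nef and big. So it is equivalent to an effective divisor $G'$ such that the log discrepancies of $(Z,\Delta_Z+G')$ are at least $\eps'=\delta/2$. Let $H'\sim\frac s2H$ be general with small coefficients, and put $\Theta_V=\Delta+\nu_*G'+H'$. Then $(V,\Theta_V)$ is $\eps'$-lc and satisfies (i).

In (ii), let $\mu$ be the multiplicity of $E$ in $\pi^*C$, and let $\theta$ be its coefficient in $\Theta'$. The coefficient of $C$ in $\Delta$ is at least $1-(1-\theta)/\mu$. Therefore $\mu=1$ and $\theta\le1/3$.
\end{proof}

\section{Proofs of main results}\label{sec:proof}

Theorem C is the case $T=\operatorname{Spec}k$ of the following relative version.

\begin{Th}\label{th:pencil}
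For every $N$ there is an integer $r(N)$, independent of $k$, with the following property. Let $f\colon Y\to B$ be a pencil with $\dim Y=N$ and more than $r(N)$ non-split fibres. Let $Y\dashrightarrow T$ be a dominant map whose generic fibre is birational, over $k(T)$, to a canonical Fano variety. Then $k(B)\subset k(T)$ inside $k(Y)$.

In particular, $Y$ is not birational to a canonical Fano variety.
\end{Th}

Its proof occupies Section \ref{sec:pencil}. We shall need the following standard observation.

\begin{Lm}\label{lem:split}
Let $Y'\to Y$ be a morphism of pencils over $B$. If $\overline Y_b$ is non-split, then so is $\overline Y{}'_b$.
\end{Lm}

\begin{proof}
Let $E$ be a split component of $\overline Y{}'_b$, and let $y\in\overline Y$ be the image of its generic point. A local equation of $\overline Y_b$ vanishes to order one along $E$, so it does not lie in the square of the maximal ideal of $y$. As $Y$ is smooth, exactly one component of $\overline Y_b$ passes through $y$, and it has multiplicity one. This component is stable under $\Gal(\bar k/k(b))$ because $y$ is.
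\end{proof}

By \cite{Is2}, a $k$-minimal geometrically rational surface $X$ with $K_X^2\le0$ is a relatively minimal conic bundle over a curve of genus zero. Such a conic bundle has $8-K_X^2$ degenerate fibres. All of them are non-split, since the Galois group interchanges their two components. So Theorem A is a consequence of the next statement.

\begin{Th}\label{th:cancel}
Let $X\to B$ be a relatively minimal conic bundle over a curve of genus zero, with more than $r(m+2)$ degenerate fibres. Then $X$ cancels $\PP^m$, and $X\times\PP^m$ is not birational to a canonical Fano variety.
\end{Th}

\begin{proof}
Theorem \ref{th:pencil} applies to the pencil $Y=X\times\PP^m\to B$ and gives the second assertion.

Suppose that $Y$ is birational to $X'\times\PP^m$. Taking $T=X'$, we obtain $k(B)\subset k(X')$. Thus $k(X)$ and $k(X')$ are the function fields of smooth projective curves $C$ and $C'$ over $k(B)$, and $C\times\PP^m$ is birational to $C'\times\PP^m$ over $k(B)$. Since $C$ is a conic, so is $C'$. The two conics split the same elements of the Brauer group of $k(B)$. By Witt's theorem, the elements split by a conic form the subgroup generated by its class \cite[Theorem 5.4.1]{GS}. Hence $C\cong C'$, and $X$ is birational to $X'$.
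\end{proof}

We turn to Theorem B. The surfaces we use are the dihedral analogues of those in \cite{BCSS}. Let $n\ge3$ be odd, and let $E/k$ be a Galois extension whose group $\Pi$ is dihedral of order $2n$. Let $K=k(\sqrt a)$ be its quadratic subfield, let $L=k(\theta)$ be the fixed field of a reflection, and let $P(x)$ be the minimal polynomial of $\theta$. Denote by $X_n\to\PP^1$ the relatively minimal conic bundle given by
\begin{equation}\label{eq:Xn}
y^2-az^2=P(x).
\end{equation}

\begin{Th}\label{th:ex}
The surface $X_n$ has the following properties.
\begin{enumerate}
\item[(i)] It is rational over $K$ and over $L$.
\item[(ii)] It has a $k$-point, and $\Pic(\overline X_n)$ is stably permutation.
\item[(iii)] If $n\ge r(m+2)$, then $X_n\times\PP^m$ is not birational to a canonical Fano variety.
\item[(iv)] $X_n\times\PP^n$ is birational to a complete intersection of $n-1$ quadrics in $\PP^{2n+1}$, which is a canonical Fano variety.
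\end{enumerate}
For $k=\QQ$ and every odd $n\geq 3$ one can choose $E$ so that $X_n$ is rational over all completions of $\QQ$.
\end{Th}

Assertions (i) and (ii) are known for surfaces of this shape. We include the short proofs.

\begin{proof}
\noindent\emph{Step 1.} Over $K$, equation \eqref{eq:Xn} reads $uv=P(x)$, so $X_n$ is rational. Number the roots $\theta_j$, $j\in\ZZ/n$, so that $\theta_0=\theta$ and $\Gal(E/L)$ interchanges $\theta_j$ and $\theta_{-j}$. Then
\begin{equation}\label{eq:Q}
P(x)=(x-\theta)\,N_{E/L}(Q(x)),\qquad Q(x)=\prod_{j=1}^{(n-1)/2}(x-\theta_j).
\end{equation}
Since $E=L(\sqrt a)$, over $L$ our surface is birational to $y^2-az^2=x-\theta$. This proves (i).

\medskip

\noindent\emph{Step 2.} As $n$ is odd, the degenerate fibres lie over the $n$ roots of $P$ and over $\infty$. The singular point of the last one is a $k$-point.

The open set $uv\ne0$ of the affine surface \eqref{eq:Xn} is, over $\bar k$, the product of $\mathbb G_{\mathrm m}$ and an open subset of $\mathbb A^1$. It has trivial Picard group, so we get an exact sequence of $\Pi$-modules
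\begin{equation}\label{eq:pic}
0\to U\to S\to\Pic(\overline X_n)\to0 .
\end{equation}
Here $S$ is the permutation module of boundary divisors. The module $U$ of units modulo constants is generated by $u$, $v$ and the $x-\theta_j$, subject to $uv=\prod(x-\theta_j)$. In other words $U=(\ZZ^2\oplus\ZZ^n)/\ZZ$, where $\ZZ^2$ and $\ZZ^n$ are permutation modules. Since $2$ and $n$ are coprime, this copy of $\ZZ$ is a direct summand, and $U$ is stably permutation.

By (i), $\Pic(\overline X_n)$ is stably permutation over $\Gal(E/K)$ and over $\Gal(E/L)$. The group $\Ext^1$ between stably permutation modules vanishes, so \eqref{eq:pic} splits over these two subgroups. Their indices are coprime, hence it splits over $\Pi$. This proves (ii).

There are $n+1$ degenerate fibres, so (iii) follows from Theorem \ref{th:cancel}.

\medskip

\noindent\emph{Step 3.} Let $\mathcal C\subset\mathbb A^2\times R_{E/k}\mathbb A^1\times R_{K/k}\mathbb A^1$ be given by
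$$N_{E/L}(w)=s_1-\theta s_0,\qquad N_{K/k}(w_\infty)=s_0 .$$
Over $\bar k$ these are $n+1$ equations $u_jv_j=\ell_j(s_0,s_1)$, where the linear forms $\ell_j$ are pairwise non-proportional. All fibres of $\mathcal C\to\mathbb A^2$ have dimension $n+1$, and the general one is irreducible. So $\mathcal C$ is an irreducible complete intersection. It is smooth outside the subset $s_0=s_1=0$, which has codimension two. Therefore $\mathcal C$ is normal and Gorenstein, and its canonical sheaf is generated by
$$\omega=ds_0\wedge ds_1\wedge\bigwedge_j\frac{du_j}{u_j}.$$
The form $\omega/(s_0s_1)$ is a product of logarithmic differentials, so it has at most a simple pole along any divisor over $\mathcal C$. It follows that $\omega$ is regular along every divisor centred in $s_0=s_1=0$. Thus $\mathcal C$ has canonical singularities.

Eliminating $s_0$ and $s_1$, we identify $\mathcal C$ with the cone over a complete intersection $\Phi\subset\PP^{2n+1}$ of $n-1$ quadrics. It has canonical singularities, and $-K_\Phi=\mathcal O(4)$.

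\medskip

\noindent\emph{Step 4.} Let $J\to\mathbb A^1$ be the variety $N_{E/L}(w)=x-\theta$. Dividing $w$ by $w_\infty$, we see that $\Phi$ is birational to $J\times\PP^1$. Consider the fibre product of $J$ and $X_n$ over the generic point of the $x$-line.

Over $k(J)$ we have $P(x)=N_{K/k}(N_{E/K}(w))$. So the conic \eqref{eq:Xn} has a point, and the fibre product is birational to $J\times\PP^1$. Over $k(X_n)$, the fibre product is the Weil restriction along $L/k$ of a conic. By \eqref{eq:Q}, this conic has the point $w=(y+\sqrt a\,z)/Q(x)$. So the fibre product is also birational to $X_n\times\PP^n$, which proves (iv).

\medskip

\noindent\emph{Step 5.} Let $k=\QQ$. As in \cite{Ku}, we obtain local rationality by making all decomposition groups cyclic. By \cite{Ya}, there is an imaginary quadratic field $K$ with an ideal class of order $n$. So $K$ has an unramified cyclic extension $E$ of degree $n$. Complex conjugation inverts ideal classes, hence $E/\QQ$ is dihedral.

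An inertia group is either trivial or generated by a reflection, and in the second case it is its own normalizer. So every decomposition group is cyclic, and it fixes either $\sqrt a$ or a root of $P$. By (i), $X_n$ is rational over every completion.
\end{proof}

\section{Proof of Theorem \ref{th:pencil}}\label{sec:pencil}

We argue by induction on the dimension, and for this we need a statement about pairs. Given a pencil $f\colon Y\to B$, put $F=f^*(-K_B)$.

\begin{Def}
A divisor $\Theta$ on $Y$ is \emph{$\eps$-admissible} if
\begin{enumerate}
\item[(a)] it is big and has snc support and coefficients in $[0,1-\eps]$;
\item[(b)] $K_Y+\Theta$ is pseudo-effective, whereas $K_Y+\Theta-tF$ is not pseudo-effective for any $t>0$.
\end{enumerate}
A point $b\in B(\bar k)$ is \emph{heavy} for $\Theta$ if every split component of $\overline Y_b$ has coefficient greater than $1/3$ in $\Theta$.
\end{Def}

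The heavy points form a finite, Galois stable set. It contains every point with a non-split fibre.

\begin{Prop}\label{prop:heavy}
For every $N$ and $\eps>0$ there is an integer $R(N,\eps)$ such that an $\eps$-admissible divisor on a pencil of dimension at most $N$ has at most $R(N,\eps)$ heavy points.
\end{Prop}

\begin{proof}
If $\dim Y=1$, then $Y=B$ and $\deg\Theta=2$, so there are at most five heavy points. Let $\dim Y=N\ge2$.

\medskip

\noindent\emph{Step 1.} We first arrange that $K_Y+\Theta$ is not big on the generic fibre of $f$.

Write $\Theta=\Theta^h+\Theta^v$, where $\Theta^v$ collects the components lying in fibres. On the generic fibre, $K_Y+\Theta^h$ is pseudo-effective and $\Theta^h$ is big. The divisor $K_Y$ is not pseudo-effective there, because this fibre is uniruled. Let $\tau\in(0,1]$ be the least number for which $K_Y+\tau\Theta^h$ is pseudo-effective on the generic fibre. By (M1), $\tau$ is rational, and the restriction of $K_Y+\tau\Theta^h$ is equivalent to an effective divisor. By minimality of $\tau$, it is not big.

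Consequently $K_Y+\tau\Theta^h+\Theta^v+tF$ is pseudo-effective for large $t$. Let $t_0$ be the least such $t$. By (b) we have $t_0\ge0$, and by (M1) it is rational. Replace $\Theta$ by
$$\tau\Theta^h+\Theta^v+t_0F,$$
where $t_0F$ is represented by a sum of general fibres with small coefficients. The new divisor is at least $\tau\Theta$, so it is big. It is $\eps$-admissible, and no heavy point has been lost.

\medskip

\noindent\emph{Step 2.} Apply (M2) to $D_t=K_Y+\Theta+tF$. We get a model $W$ on which $(W,\Theta_W)$ is $\eps$-lc and $\Theta_W$ is big. Let $\pi\colon W\to V$ and $\varphi\colon W\to T$ be the contractions defined by $D_{t_1/2,W}$ and $D_{0,W}$, respectively. The first of these divisors is the mean of the second and of the nef divisor $D_{t_1,W}$. So $\varphi=h\circ\pi$ for a contraction $h\colon V\to T$, and
$$K_W+\Theta_W\sim\varphi^*H$$
with $H$ ample on $T$. (The variety $T$ may be a point.) We claim that
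\begin{equation}\label{eq:three}
\dim V<N,\qquad k(B)\subset k(V),\qquad k(B)\not\subset k(T).
\end{equation}

By Step 1, no $D_t$ is big, which gives the first assertion. A multiple of $D_0$ has a non-zero section. Its products with the sections of a suitable multiple of $F$ are sections of a multiple of $D_{t_1/2}$, and their ratios generate $k(B)$. This gives the second one.

Suppose that $k(B)\subset k(T)$. Then, on a common resolution of $Y$ and $W$, no component of a fibre over $B$ dominates $T$. So $\varphi^*H-tF$ is equivalent to an effective divisor for small $t>0$. By (M2) the same is true of $D_0-tF$, contrary to (b). This proves \eqref{eq:three}.

\medskip

\noindent\emph{Step 3.} We now construct an admissible divisor on a resolution of $V$.

Lemma \ref{lem:base}, applied to $\pi$, gives an $\eps'$-lc pair $(V,\Theta_V)$ with $K_V+\Theta_V\sim h^*H$. Choose a resolution $\nu\colon Z\to V$ on which the map to $B$ is a morphism. We require that the exceptional locus, the strict transform of $\Theta_V$ and the fibres over the heavy points of $\Theta$ together form an snc divisor. The generic fibre of $Z\to B$ is dominated by that of $f$, so $Z\to B$ is a pencil. Denote by $F_Z$ the pull-back of $-K_B$.

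Let $\Theta_Z$ be obtained from the strict transform of $\Theta_V$ by giving the coefficient $1-\eps'$ to

$\bullet$ every $\nu$-exceptional prime divisor;

$\bullet$ every component of a fibre over a heavy point of $\Theta$ that does not dominate $T$.

The support of $\Theta_Z$ contains the preimage of an ample divisor, so $\Theta_Z$ is big. Since $(V,\Theta_V)$ is $\eps'$-lc, we have
$$K_Z+\Theta_Z\sim\nu^*h^*H+G,$$
where $G$ is effective and each of its components is $\nu$-exceptional or does not dominate $T$. In particular, $K_Z+\Theta_Z$ is pseudo-effective.

The field $k(T)$ is algebraically closed in $k(V)$. So by \eqref{eq:three} the map to $B$ is non-constant on a general fibre of $h$. A general complete intersection curve in such a fibre avoids the image of the exceptional locus. These curves lift to a covering family on $\overline Z$, on which $K_Z+\Theta_Z$ has degree zero and $F_Z$ has positive degree. Hence $K_Z+\Theta_Z-tF_Z$ is not pseudo-effective for $t>0$, and $\Theta_Z$ is $\eps'$-admissible.

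By induction, $\Theta_Z$ has at most $R(N-1,\eps')$ heavy points.

\medskip

\noindent\emph{Step 4.} Let $\Sigma$ be the set of points that are heavy for $\Theta$ but not for $\Theta_Z$. It remains to bound its cardinality.

For $b\in\Sigma$ choose a split component $C_b$ of $\overline Z_b$ with coefficient at most $1/3$ in $\Theta_Z$. Since $1-\eps'\ge1/2$, it is a prime divisor on $\overline V$ and dominates $\overline T$. Its coefficient in $\Theta_V$ is at most $1/3$.

Suppose that only one prime divisor $E\subset\overline W$ dominates $C_b$. Then $E$ is stable under $\Gal(\bar k/k(b))$. By Lemma \ref{lem:base}(ii), a local parameter at $b$ vanishes to order one along $E$, and $E$ has coefficient at most $1/3$ in $\Theta_W$. The map $Y\dashrightarrow W$ extracts no divisors, so $E$ is a split component of $\overline Y_b$ with coefficient at most $1/3$ in $\Theta$. This is impossible, as $b$ is heavy. Thus at least two prime divisors of $\overline W$ dominate $C_b$.

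Let $\pi'\colon W'\to V'$ be the restriction of $\pi$ to the geometric generic fibres over $T$. Choose a component $C'_b$ of the restriction of $C_b$ to $V'$. The prime divisors $C'_b$, $b\in\Sigma$, are pairwise distinct. Each is dominated by two distinct prime divisors $E_b$, $E'_b$ of $W'$.

The classes of the $E_b$ are linearly independent in $\Cl(W')$. Indeed, let $\sum a_bE_b$ be the divisor of a function $\psi$. Then $\psi$ has neither zeros nor poles on the generic fibre of $\pi'$, so it comes from $V'$. It has order zero along $E'_b$, hence along $C'_b$, hence along $E_b$. Therefore all the $a_b$ vanish.

The restriction $\Theta'$ of $\Theta_W$ to $W'$ is big, the pair $(W',\Theta')$ is $\eps$-lc, and $K_{W'}+\Theta'\sim0$. By \eqref{eq:rank}, $\Sigma$ has at most $\rho(N,\eps)$ elements. So in dimension $N$ the number of heavy points is at most $R(N-1,\eps')+\rho(N,\eps)$, and the induction is complete.
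\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pencil}]
Put $r(N)=R(N,1/2)$. Suppose that $k(B)\not\subset k(T)$, and let $\Phi$ be a canonical Fano variety over $k(T)$ with function field $k(Y)$. The map to $B$ is then non-constant on $\Phi$.

By Lemma \ref{lem:split}, we may replace $Y$ by a higher model. So we can assume that $T$ is projective, that $g\colon Y\to T$ is a morphism, and that its generic fibre is a resolution of $\Phi$. Choose $q\ge2$ such that $-qK_\Phi$ is very ample. Let $A\subset Y$ be the closure of the pull-back of a general member of $|-qK_\Phi|$. After blowing up outside the generic fibre, we may assume that $A$ is smooth. Put
$$\Theta=\frac1qA+\frac12g^*H,$$
where $H$ is a general member of a sufficiently ample linear system on $T$ (and $H=0$ if $T$ is a point).

Since $A$ is big over $T$, the divisor $\Theta$ is big. Since $\Phi$ has canonical singularities, the restriction of $K_Y+\Theta$ to the generic fibre of $g$ is equivalent to an effective divisor exceptional over $\Phi$. So $K_Y+\Theta$ is pseudo-effective once $H$ is ample enough. On general complete intersection curves in $\Phi$, it has degree zero, while $F$ has positive degree. Thus $\Theta$ is $1/2$-admissible. By Proposition \ref{prop:heavy}, $f$ has at most $r(N)$ non-split fibres, a contradiction.
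\end{proof}

\section{Plane Cremona group}\label{sec:cremona}

Theorem \ref{th:pencil} has a geometric counterpart, in which a finite group takes over the role of the Galois group. Let $G\subset\Cr_2(\mathbb C)$ be finite. We view it in $\Cr_N(\mathbb C)$ by letting it act trivially on $N-2$ further variables. We may regularize $G$ on a smooth projective surface $X$. If $G$ is conjugate in some $\Cr_N(\mathbb C)$ to a subgroup of $\PGL_{N+1}(\mathbb C)$, then
\begin{equation}\label{eq:H1}
H^1(G',\Pic(X))=0\quad\text{for all subgroups }G'\le G,
\end{equation}
by a theorem of Bogomolov and Prokhorov \cite{BP}. For a given $N$ there is a further constraint.

\begin{Prop}\label{prop:cremona}
Let $X\to\PP^1$ be a relatively $G$-minimal conic bundle with more than $r(N)$ degenerate fibres. Then $G$ is not conjugate in $\Cr_N(\mathbb C)$ to a subgroup of $\PGL_{N+1}(\mathbb C)$.
\end{Prop}

\begin{proof}
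We use twisting, as in \cite{DR}. Choose a Galois extension $E/k$ with group $G$, where $k\supset\mathbb C$. The twist of $X\times\PP^{N-2}\to\PP^1$ by this extension is a pencil $Y\to B$ over $k$. By relative minimality, the stabilizer in $G$ of each degenerate fibre interchanges its components. So the corresponding fibres of $Y\to B$ are non-split.

An equivariant birational map $X\times\PP^{N-2}\dashrightarrow\PP^N$ would twist to a birational map from $Y$ to a Severi--Brauer variety. This is excluded by Theorem \ref{th:pencil}.
\end{proof}

\begin{Ex}
Prokhorov \cite{Pr} classified the minimal actions satisfying \eqref{eq:H1}. His list contains, for odd $n$, an action of the binary dihedral group of order $4n$ on a conic bundle with $n+2$ degenerate fibres. By Proposition \ref{prop:cremona}, for each $N$ only finitely many of these actions can become linear in $\Cr_N(\mathbb C)$. Thus there is no $N$ for which \eqref{eq:H1} is sufficient for linearization in $\Cr_N(\mathbb C)$, even for groups all of whose Sylow subgroups are cyclic.
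\end{Ex}

\section{Concluding remarks}\label{sec:concl}

We close with two comments on the limits of the method, and a question.

\begin{Rk}
The constant $r(N)$ of Theorem \ref{th:pencil} is not effective, because those of \cite{Bi1} and \cite{Bi2} are not. It must depend on $N$. Indeed, Theorem \ref{th:ex}(iv) gives a pencil with $n+1$ non-split fibres on a variety birational to a canonical Fano variety of dimension $n+2$. So $r(N)\ge N-1$ for odd $N\ge5$. In particular, the stable irrationality of $X_n$, if true, cannot be proved by excluding Fano models.
\end{Rk}

\begin{Rk}
Rational connectedness of the fibres was used only to have $\tau>0$ in Step 1 of the proof of Proposition \ref{prop:heavy}. We do not know whether Theorem C needs it, even for $N=2$.
\end{Rk}

\begin{Qu}
Let $Y$ be a smooth projective $k$-rational surface, and let $Y\to\PP^1$ be a morphism with geometrically integral generic fibre of arbitrary genus. Is the number of its non-split fibres bounded by an absolute constant?
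\end{Qu}

A positive answer would settle the alternative of Remark \ref{rem:open}. If $X_n\times\PP^m$ were birational to $\PP^{m+2}$, we could restrict the function $x$ to a general plane and resolve its indeterminacy. By Bertini's theorem and the argument of Lemma \ref{lem:split}, this would give such a morphism with at least $n+1$ non-split fibres. So $X_n$ would not be stably rational for large $n$.

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem[BCSS]{BCSS} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. \textbf{121} (1985), 283--318.

\bibitem[Bi1]{Bi1} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

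\bibitem[Bi2]{Bi2} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy, S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. \textbf{226} (2021), 211--318.

\bibitem[BP]{BP} F. Bogomolov, Yu. Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, I}, Cent. Eur. J. Math. \textbf{11} (2013), 2099--2105.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. \textbf{54} (1987), 375--492.

\bibitem[DR]{DR} A. Duncan, Z. Reichstein, \emph{Versality of algebraic group actions and rational points on twisted varieties}, J. Algebraic Geom. \textbf{24} (2015), 499--530.

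\bibitem[GS]{GS} P. Gille, T. Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, 2nd ed., Cambridge Univ. Press, 2017.

\bibitem[Is1]{Is1} V. A. Iskovskikh, \emph{Rational surfaces with a pencil of rational curves}, Mat. Sb. \textbf{74} (1967), 608--638.

\bibitem[Is2]{Is2} V. A. Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 19--43.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Conic bundles that are not birational to numerical Calabi--Yau pairs}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017), Art. 1.

\bibitem[Ku]{Ku} B. Kunyavski\u\i, \emph{Linearization of finite subgroups of Cremona groups over non-closed fields}, arXiv preprint, 2025.

\bibitem[LM]{LM} S. Lyu, T. Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

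\bibitem[Ma]{Ma} Yu. I. Manin, \emph{Cubic Forms: Algebra, Geometry, Arithmetic}, 2nd ed., North-Holland, 1986.

\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{On stable conjugacy of finite subgroups of the plane Cremona group, II}, Michigan Math. J. \textbf{64} (2015), 293--318.

\bibitem[Sa]{Sa} V. G. Sarkisov, \emph{Birational automorphisms of conic bundles}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 918--945.

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Stably rational irrational varieties}, The Fano Conference, Univ. Torino, 2004, 693--700.

\bibitem[Sk]{Sk} A. N. Skorobogatov, \emph{Descent on fibrations over the projective line}, Amer. J. Math. \textbf{118} (1996), 905--923.

\bibitem[TY]{TY} Yu. Tschinkel, K. Yang, \emph{Potentially stably rational del Pezzo surfaces over nonclosed fields}, Combinatorial and Additive Number Theory III, Springer, 2020, 227--233.

\bibitem[TZ]{TZ} Yu. Tschinkel, Zh. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

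\bibitem[UT]{UT} \emph{Stably irrational universal torsors over geometrically rational surfaces}, preprint, arXiv:2612.51127.

\bibitem[Ya]{Ya} Y. Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. \textbf{7} (1970), 57--76.

\end{thebibliography}

\end{document}
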